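\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fkc}{\mathfrak{c}}
\newcommand{\fkg}{\mathfrak{g}}
\newcommand{\fkn}{\mathfrak{n}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\pl}{\widehat{\mu}^{\mathrm{pl}}}
\DeclareMathOperator{\Aut}{Aut}
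\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{On fields of rationality and principal congruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give short proofs of the two theorems of Shin and Templier on the field of rationality $\Q(\pi)$ of an automorphic representation $\pi$, by restricting $\pi$ to compact open subgroups. The first theorem is the finiteness of the set of discrete $\pi$ with $[\Q(\pi):\Q]$ bounded, once the infinitesimal character and the set of ramified places are fixed. We obtain it for every connected reductive group. The second says that the $\pi$ with $[\Q(\pi):\Q]$ bounded are rare in a family of growing principal congruence level. We obtain it for every sequence of levels, and with a power saving. The local Langlands correspondence, endoscopy and Galois representations are not used.
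\end{abstract}

\maketitle

\section{Introduction}

\subsection{Modular form case}

The Hecke eigenvalues of a cuspidal eigenform $f$ generate a number field $\Q(f)$. Serre \cite[Thm 5]{Ser97} showed that among the eigenforms of fixed weight and level $\Gamma_0(N)$, the proportion with $[\Q(f):\Q]\le A$ tends to zero as $N\to\infty$ through integers prime to a fixed $p$. His argument takes place at $p$. The eigenvalue $a_p(f)$ is an algebraic integer with bounded conjugates, so a bound on its degree confines it to a finite set, and equidistribution shows that a finite set is seldom hit.

For principal congruence subgroups one can look at the primes \emph{dividing} the level instead. The space of cusp forms of fixed weight and prime level $\Gamma(p)$ has dimension of order $p^3$, and each irreducible representation $\tau$ of $SL_2(\F_p)$ occurs in it $O(\dim\tau)$ times. Apart from boundedly many exceptions, $\tau$ is attached to a character $\theta$ of a torus and its traces generate the field of values of $\theta+\theta^{-1}$. So only boundedly many $\tau$ have a character field of bounded degree, and together they fill a subspace of dimension $O(p^2)$. This paper carries out the same idea for reductive groups and arbitrary levels.

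\subsection{Main results}

Let $G\ne\{1\}$ be a connected reductive group over a number field $F$, and let $\pi=\pi^\infty\otimes\pi_\infty$ be an automorphic representation of $G(\A_F)$. The field of rationality $\Q(\pi)$ is the fixed field of $\{\sigma\in\Aut(\C):(\pi^\infty)^\sigma\simeq\pi^\infty\}$. An integer $A\ge1$ is fixed throughout the paper.

\begin{thm}\label{t:fin}
Let $S$ be a finite set of places of $F$ containing the infinite places and those where $G$ is ramified. Let $\chi_\infty$ be an infinitesimal character for $G(F\otimes_\Q\R)$. Then only finitely many discrete automorphic representations $\pi$ of $G(\A_F)$ are unramified outside $S$, have infinitesimal character $\chi_\infty$, and satisfy $[\Q(\pi):\Q]\le A$.
\end{thm}

Shin and Templier conjectured this, and proved it for general linear groups and quasi-split classical groups \cite[Conj 1.5, Thm 1.6]{ST14}.

For the second result assume that $F$ is totally real and that $G(F\otimes_\Q\R)$ has a compact maximal torus. All the classical groups in \cite[\S6]{ST14}, including the non-quasi-split unitary groups, are of this kind. Consider the level aspect family $\cF_x=\cF(\fkn_x,\widehat f_{S_0},\xi)$ of that paper. It is the multi-set of discrete automorphic representations of principal congruence level $\fkn_x$ and regular weight $\xi$, subject to a local condition $\widehat f_{S_0}$ at a finite set of places $S_0$. The definition is recalled in \S\ref{sub:level}. Let $\cF_x^{\le A}$ be the part of $\cF_x$ on which $[\Q(\pi):\Q]\le A$.

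\begin{thm}\label{t:growth}
There is $\delta>0$, depending only on $G$, such that for any sequence of levels with $\N(\fkn_x)\to\infty$,
\[
|\cF_x^{\le A}|\ \ll\ |\cF_x|\,\N(\fkn_x)^{-1/7}\ \ll\ |\cF_x|^{1-\delta}\qquad\text{as }x\to\infty.
\]
In particular $|\cF_x^{\le A}|/|\cF_x|\to0$, and $|\cF_x^{\le A}|\ll_R|\cF_x|/(\log|\cF_x|)^R$ for every $R>0$.
\end{thm}

This contains \cite[Thm 1.7]{ST14}. There the limit is obtained if some fixed prime either is eventually prime to $\fkn_x$ or divides it to an order tending to infinity. The logarithmic saving is obtained for $R$ up to the sum of the ranks of $G$ at the unramified primes of the first kind. The power saving answers \cite[Question 6.5]{ST14}.

The proofs in \cite{ST14} transfer $\pi$ to $GL_n$ by endoscopy and check that the transfer respects $\Aut(\C)$. Finiteness then comes from the local Langlands correspondence. Growth comes from Serre's method, which requires purity and integrality of the Galois representations in the cohomology of Shimura varieties, as well as Plancherel equidistribution with error terms. The closest later work is that of Binder, who removed the auxiliary prime for Hilbert modular forms \cite{Bin1} and for quasi-split unitary groups with fixed central character \cite{Bin2}. The idea of exploiting large primes dividing the level is found in his papers. He shows that for large $p$, positive depth forces a large field of rationality for tempered representations of $GL_n$, and he bounds the contribution of the remaining discrete series. Sakugawa and Sugiyama \cite{SS} supply the integrality in Serre's method without Galois representations, for Hilbert and Siegel modular forms.

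Let us sketch our argument. The characters $\chi_X$ of an abelian quotient of two congruence subgroups of $G(F_v)$ are indexed by elements $X$ of the Lie algebra. An automorphism of $\C$ takes $\chi_X$ to $\chi_{uX}$ for a unit $u$. If the automorphism fixes $\pi_v$ and $\chi_X$ occurs in $\pi_v$, then $X$ is nearly conjugate to $uX$. When $\Q(\pi_v)$ has bounded degree we may take for $u$ a fixed integer greater than $1$, so that $X$ is nearly nilpotent (Lemma \ref{l:key}). This is used twice. A nearly nilpotent $X$ can be conjugated so as to lower the level, which gives Theorem \ref{t:fin}. Nearly nilpotent $X$ are also rare, while the family fits into a bounded number of copies of the regular representation of $G(\cO_F/\fkn_x)$. This gives Theorem \ref{t:growth}, once the primes dividing the level exactly once have been treated as in the example of $SL_2(\F_p)$.

The tools are classical. The intertwining of the $\chi_X$ and the lowering of the level go back to Howe \cite{How77}, and underlie the minimal $K$-types of Moy and Prasad \cite{MP94}. Lemma \ref{l:series} is a form of the associativity of depth zero types \cite{MP96}. We prove what we need of these. The deduction of Theorem \ref{t:fin} from a bound on the level follows \cite{ST14}. Comparing automorphic multiplicities with the representation theory of a finite covering group is in the spirit of Sarnak and Xue \cite{SX91}. Besides structure theory we quote Harish-Chandra's finiteness theorem, the first properties of Deligne--Lusztig characters, basic facts on the cohomology of arithmetic groups, and the asymptotic size of the whole family $\cF_x$. Each is stated where it is used.

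\subsection{Organization}

Section \ref{s:rat} proves the key local lemma. Section \ref{s:fin} deduces Theorem \ref{t:fin}, and Section \ref{s:growth} deduces Theorem \ref{t:growth}. These two sections are independent of each other.

\subsection{Notation and convention}

\begin{itemize}
\item We fix a closed embedding $G\subset GL_m$ over $F$, so that $\fkg:=\Lie G\subset M_m$.
\item For a finite place $v$, write $\cO_v$, $\varpi_v$, $q_v$ for the integers, a uniformizer and the residue cardinality of $F_v$. The absolute value satisfies $|\varpi_v|=q_v^{-1}$.
\item $K_v(0):=G(F_v)\cap GL_m(\cO_v)$, and $K_v(k)$ is its subgroup of elements congruent to $1$ modulo $\varpi_v^k$.
\item $K:=\prod_vK_v(0)$ and $K(\fkn):=\prod_vK_v(\ord_v\fkn)$ for a nonzero ideal $\fkn\subset\cO_F$ of norm $\N(\fkn)$. Note that $[K:K(\fkn)]\le\N(\fkn)^{m^2}$.
\item Unramified representations are defined by fixed hyperspecial subgroups, equal to $K_v(0)$ for almost all $v$.
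\item For a complex representation $\pi$ and $\sigma\in\Aut(\C)$, put $\pi^\sigma:=\pi\otimes_{\C,\sigma}\C$.
\item Implied constants may depend on $F$, $G\subset GL_m$, $A$ and the fixed data defining the family. They do not depend on $v$ or on the level unless we say so.
\end{itemize}

\section{Field of rationality}\label{s:rat}

In this section, and again in \S\ref{sub:bounded}, \S\ref{sub:sparsity} and \S\ref{sub:DL}, we work at one finite place $v$ above a prime $p$. We drop $v$ from $\cO_v,\varpi_v,q_v$ and write $K_k$ for $K_v(k)$.

\subsection{Conjugates of a local representation}

For an irreducible smooth representation $\pi$ of $G(F_v)$, let $\Q(\pi)$ be the fixed field of $\{\sigma:\pi^\sigma\simeq\pi\}$. Let $\Irr_v^{\le A}$ be the set of such $\pi$ with $[\Q(\pi):\Q]\le A$. An automorphism which fixes the finite part of an automorphic representation fixes each of its factors. So if an automorphic representation has a field of rationality of degree at most $A$, its component at $v$ lies in $\Irr_v^{\le A}$.

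Put $\ell:=2$ if $p$ is odd and $\ell:=3$ if $p=2$. Set $u:=\ell^{A!}$.

\begin{lem}\label{l:orbit}
Let $\pi\in\Irr_v^{\le A}$. The $\Aut(\C)$-orbit of $\pi$ has at most $A$ elements. Moreover $\pi$ is fixed by an automorphism of $\C$ which raises every $p$-power root of unity to the power $u$.
\end{lem}

\begin{proof}
Give $K_0$ volume $1$, and let $f\in C_c^\infty(G(F_v))$ have rational values. Then $\tr\pi^\sigma(f)=\sigma(\tr\pi(f))$, whence $\tr\pi(f)\in\Q(\pi)$. These traces determine an irreducible representation, so $\pi^\sigma$ depends only on $\sigma|_{\Q(\pi)}$. This proves the first assertion. For the second, take $\sigma$ acting by $\zeta\mapsto\zeta^\ell$ on the $p$-power roots of unity. Then $\sigma^{A!}$ acts trivially on the orbit of $\pi$.
\end{proof}

\subsection{Characters of congruence subgroups}\label{sub:char}

The form $\tr(XY)$ is nondegenerate on $\fkg$, since it is negative definite on the Lie algebra of a compact real form of $G(\C)$. For an $\cO$-lattice $\Lambda\subset\fkg(F_v)$ let $\Lambda^*$ be the dual lattice. Put $L:=\fkg(F_v)\cap M_m(\cO)$. Call $v$ \textbf{good} if
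\begin{itemize}
\item $p$ is odd, unramified in $F$, and prime to $u^2-1=4^{A!}-1$,
\item $L^*=L$, and the closure of $G$ in $GL_m$ over $\cO$ is a reductive group scheme.
\end{itemize}
All but finitely many places are good. Set $c:=0$ if $v$ is good and $c:=\ord_v(p)$ otherwise.

For $a>c$ the logarithm series is a bijection $K_a\to\varpi^aL$, and $\log y\equiv y-1$ modulo $\varpi^{2a-c}M_m(\cO)$ for $y\in K_a$. Given $k>c$, put
\[
h=h(k):=\lfloor (k-c)/2\rfloor .
\]
Then $k-h>c$ and $2(k-h)-c\ge k$, so $\log$ induces a group isomorphism $K_{k-h}/K_k\simeq\varpi^{k-h}L/\varpi^kL$. Fix a character $\psi$ of $F_v$ which is trivial on $\cO$ but not on $\varpi^{-1}\cO$. The characters of $K_{k-h}/K_k$ are then
\[
\chi_X(y):=\psi\bigl(\varpi^{-k}\tr(X\log y)\bigr),\qquad X\in L^*/\varpi^hL^*.
\]

\begin{lem}\label{l:key}
For each $j\ge1$ there is a constant $C_{j,v}$ with the following property. If $k>c$, $X\in L^*$, and the character $\chi_X$ of $K_{k-h}$ occurs in some $\pi\in\Irr_v^{\le A}$, then
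\[
|\tr X^j|\le C_{j,v}\,q^{-h}.
\]
If $v$ is good one can take $C_{2,v}=1$.
\end{lem}

\begin{proof}
The values of $\chi_X$ are $p$-power roots of unity, so by Lemma \ref{l:orbit} the character $\chi_X^u=\chi_{uX}$ also occurs in $\pi$. Let $w\ne0$ be a $\chi_X$-eigenvector. Its translates span $\pi$, so some $\pi(g)w$ has a nonzero projection to the $\chi_{uX}$-eigenspace of $K_{k-h}$. Hence $\chi_X(g^{-1}yg)=\chi_{uX}(y)$ for all $y\in K_{k-h}\cap gK_{k-h}g^{-1}$. As $\log y$ runs through $\varpi^{k-h}(L\cap gLg^{-1})$, this says that
\[
gXg^{-1}-uX\in\varpi^h(L\cap gLg^{-1})^*=\varpi^hL^*+\varpi^hgL^*g^{-1}.
\]
Since $u$ is a unit, there are $X',X''\in X+\varpi^hL^*$ with $gX'g^{-1}=uX''$. Thus $\tr (X')^j=u^j\tr (X'')^j$. Choose $d\ge0$ with $\varpi^dL^*\subset M_m(\cO)$. Both $\tr(X')^j$ and $\tr(X'')^j$ lie in $\tr X^j+\varpi^{h-jd}\cO$, and so
\[
(u^j-1)\tr X^j\in\varpi^{h-jd}\cO.
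\]
Take $C_{j,v}:=q^{jd}/|u^j-1|$. At a good place we can choose $d=0$, and $|u^2-1|=1$.
\end{proof}

\section{Finiteness results}\label{s:fin}

\subsection{Bounded degree implies bounded level}\label{sub:bounded}

\begin{prop}\label{p:level}
There is $k_v\ge0$ such that every $\pi\in\Irr_v^{\le A}$ has a nonzero $K_{k_v}$-fixed vector.
\end{prop}

\begin{proof}
Suppose not. Then there are $\pi_i\in\Irr_v^{\le A}$ for which the least $k_i$ with $\pi_i^{K_{k_i}}\ne0$ tends to infinity. Put $h_i:=h(k_i)$, which also tends to infinity. The abelian group $K_{k_i-h_i}/K_{k_i}$ has an eigenvector $w_i\neq0$ in $\pi_i^{K_{k_i}}$, with character $\chi_{X_i}$ say. Passing to a subsequence, we may assume that $X_i\to X$ in the compact set $L^*$.

Lemma \ref{l:key} gives $\tr X^j=0$ for all $j\ge1$, so $X$ is nilpotent. By the Jacobson--Morozov theorem there is a cocharacter $\lambda$ of $G$ over $F_v$ with $\lambda(t)X\lambda(t)^{-1}=t^2X$. Put $g:=\lambda(\varpi)$. As $g$ does not depend on $i$, for all large $i$ we have
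\[
gX_ig^{-1}\in\varpi L^*\qquad\text{and}\qquad g^{-1}K_{k_i-1}\,g\subset K_{k_i-h_i}.
\]
For $y\in K_{k_i-1}$ the element $g^{-1}yg$ therefore acts on $w_i$ by
\[
\psi\bigl(\varpi^{-k_i}\tr(gX_ig^{-1}\log y)\bigr)=1.
\]
So $K_{k_i-1}$ fixes $\pi_i(g)w_i$, contrary to the choice of $k_i$.
\end{proof}

\subsection{Proof of Theorem \ref{t:fin}}

Harish-Chandra's finiteness theorem (\cite[Thm 1]{HC68}, \cite[4.3]{BJ79}) implies that for a given compact open subgroup $U\subset G(\A_F^\infty)$, only finitely many discrete automorphic representations have infinitesimal character $\chi_\infty$ and a nonzero $U$-fixed vector. Take for $U$ the product of the groups $K_v(k_v)$ at the finite $v\in S$ and the hyperspecial subgroups outside $S$. By Proposition \ref{p:level}, every $\pi$ in Theorem \ref{t:fin} has a nonzero $U$-fixed vector. \qed

\section{Growth of fields of rationality in families}\label{s:growth}

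\subsection{Sparsity in the regular representation}\label{sub:sparsity}

Let $\Sigma_v(k)$ be the set of irreducible representations of $K_0/K_k$ which occur in some member of $\Irr_v^{\le A}$. The share of the regular representation which they occupy is
\[
\mu_v(k):=\frac1{[K_0:K_k]}\sum_{\tau\in\Sigma_v(k)}(\dim\tau)^2\ \le\ 1.
\]

\begin{prop}\label{p:sparse}
There is a constant $C$ such that $\mu_v(k)\le Cq_v^{-k/6}$ for all finite places $v$ and all $k\ge1$.
\end{prop}

\begin{proof}
Let $k>c$. The regular representation of $K_0/K_k$ contains all characters of the subgroup $K_{k-h}/K_k$ equally often. Hence $\mu_v(k)$ is at most the proportion of those characters which occur in a member of $\Sigma_v(k)$. By Lemma \ref{l:key},
\[
\mu_v(k)\le\vol\{X\in L^*:|\tr X^2|\le C_{2,v}q^{-h}\},\qquad\text{where }\vol(L^*)=1.
\]
Choose an $\cO$-basis of $L^*$ whose first vector $e$ has $\alpha:=\tr e^2\ne0$. If $v$ is good we can take $\alpha$ to be a unit. Fix all coordinates of $X$ except the first one, $t$. Then $\tr X^2=\alpha(t-t_1)(t-t_2)$ with $t_1,t_2\in\overline F_v$. The inequality above puts $t$ within distance $\epsilon:=(C_{2,v}q^{-h}/|\alpha|)^{1/2}$ of $t_1$ or of $t_2$. A subset of $\cO$ of diameter at most $\epsilon$ has measure at most $\epsilon$. Therefore
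\[
\mu_v(k)\le2\,(C_{2,v}/|\alpha|)^{1/2}\,q^{-h/2}.
\]
For fixed $v$ this is $O_v(q^{-k/4})$, which settles the finitely many places that are not good. If $v$ is good and $k\ge2$, then $h=\lfloor k/2\rfloor\ge k/3$ and we get $\mu_v(k)\le2q^{-k/6}$. The remaining case, with $v$ good and $k=1$, is Lemma \ref{l:k=1} below.
\end{proof}

\subsection{The case of the residue field}\label{sub:DL}

Let $v$ be good. Then $K_0/K_1=\sG(\F_q)$ for a connected reductive group $\sG$ over $\F_q$, with the same absolute rank $r\ge1$ and absolute Weyl group $W$ as $G$. Deligne and Lusztig attach a virtual character $R_\sT^\sG(\theta)$ to each maximal $\F_q$-torus $\sT\subset\sG$ and each character $\theta$ of $\sT(\F_q)$. The \emph{series} $\cE(\sT,\theta)$ is the set of irreducible constituents of the $R_{\sT'}^\sG(\theta')$ with $(\sT',\theta')$ geometrically conjugate to $(\sT,\theta)$. We use the following facts from \cite{DL76}; see also \cite[Ch.~7]{Car85}.

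\begin{enumerate}[(a)]
\item The series partition the irreducible characters of $\sG(\F_q)$, and distinct geometric conjugacy classes give disjoint series. For fixed $\sT$, at most $|W|$ characters $\theta$ lie in one geometric conjugacy class (5.4, 5.5, 6.3, 7.7).
\item $\sigma\circ R_\sT^\sG(\theta)=R_\sT^\sG(\sigma\circ\theta)$ for $\sigma\in\Aut(\C)$ (4.2).
\item The regular character is $\sum_\sT\sum_\theta c_\sT R_\sT^\sG(\theta)$ for certain $c_\sT\in\Q$. The value of $c_\sT R_\sT^\sG(\theta)$ at $1$ is positive and independent of $\theta$ (7.1, 7.5).
\item If $\sP$ is a parabolic $\F_q$-subgroup with Levi factor $\sM\supset\sT$ defined over $\F_q$, then parabolic induction $\Ind_\sP^\sG$ takes $R_\sT^\sM(\theta)$ to $R_\sT^\sG(\theta)$ (8.2).
\end{enumerate}

\begin{lem}\label{l:series}
Let $\pi$ be an irreducible smooth representation of $G(F_v)$ with $\pi^{K_1}\ne0$. Then all irreducible constituents of $\pi^{K_1}$ lie in a single series, denoted $\cE(\pi)$.
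\end{lem}

\begin{proof}
Let $\tau,\tau'\subset\pi^{K_1}$ be irreducible, and let $\mathrm{pr}:\pi\to\tau'$ be a $K_0$-equivariant projection. The translates of $\tau$ span $\pi$, so $\Phi:=\mathrm{pr}\circ\pi(g)|_\tau$ is nonzero for some $g$. This property depends only on $K_0gK_0$. By the Cartan decomposition we may thus take $g=\lambda(\varpi)$ for a cocharacter $\lambda$ defined over $\cO$. Let $P=MN$ and $P^-=MN^-$ be the opposite parabolic subgroups over $\cO$ attached to $\lambda$. Then $g$ centralizes $M$, and
\[
gN(\cO)g^{-1}\subset K_1,\qquad g^{-1}N^-(\cO)g\subset K_1.
\]
So $\Phi$ is a nonzero $M(\F_q)$-map from the $N(\F_q)$-coinvariants of $\tau$ to the $N^-(\F_q)$-invariants of $\tau'$. Write $\sM,\sP,\sP^-$ for the special fibres. By Frobenius reciprocity there is an irreducible representation $\rho$ of $\sM(\F_q)$ with $\tau\subset\Ind_\sP^\sG\rho$ and $\tau'\subset\Ind_{\sP^-}^\sG\rho$.

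Say $\rho$ lies in the series of $(\sT,\theta)$ for $\sM$. The part of the regular representation of $\sM(\F_q)$ belonging to this series contains $\rho$. By (a) and (c), its character is a linear combination of $R_{\sT'}^\sM(\theta')$ with $(\sT',\theta')$ geometrically conjugate to $(\sT,\theta)$. Applying (d) to $\sP$ and to $\sP^-$, we find $\tau,\tau'\in\cE(\sT,\theta)$.
\end{proof}

\begin{lem}\label{l:k=1}
We have $\mu_v(1)\ll q_v^{-1}$, uniformly in the good place $v$.
\end{lem}

\begin{proof}
Call $(\sT,\theta)$ \emph{relevant} if $\cE(\sT,\theta)=\cE(\pi)$ for some $\pi\in\Irr_v^{\le A}$ with $\pi^{K_1}\neq0$. In that case $\cE(\sT,\sigma\circ\theta)=\cE(\pi^\sigma)$ by (b). By Lemma \ref{l:orbit} and (a), the character $\theta$ has at most $A|W|$ conjugates under $\Aut(\C)$. So its order divides the integer $B:=\mathrm{lcm}\{n:\varphi(n)\le A|W|\}$, where $\varphi$ is Euler's function.

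The abelian group $\sT(\F_q)$ is generated by $r$ elements and has order at least $(q-1)^r$. Hence for each $\sT$ the proportion of relevant $\theta$ is at most $B^r/(q-1)^r$. Project the identity in (c) to the series of the relevant pairs, which contain $\Sigma_v(1)$, and evaluate at $1$. This gives
\[
\sum_{\tau\in\Sigma_v(1)}(\dim\tau)^2\le\sum_{(\sT,\theta)\text{ relevant}}c_\sT R_\sT^\sG(\theta)(1)\le\frac{B^r}{(q-1)^r}\,|\sG(\F_q)|.\qedhere
\]
\end{proof}

\subsection{Families in level aspect}\label{sub:level}

From now on $F$ is totally real and $G_\infty:=G(F\otimes_\Q\R)$ has a compact maximal torus. The families of \cite[\S6.1]{ST14} are defined by the following data.

\begin{itemize}
\item An irreducible algebraic representation $\xi$ of $\Res_{F/\Q}G$ over $\C$ with regular highest weight.
\item A finite set $S_0$ of finite places, possibly empty, and a function $\widehat f_{S_0}\ge0$ on the unitary dual of $G(F_{S_0})$ with Plancherel integral $\pl(\widehat f_{S_0})>0$. It is well-behaved in the sense of \cite[\S9.1]{ST16}. In particular it is bounded and supported on finitely many Bernstein components, so a single compact open subgroup has nonzero fixed vectors in all representations in its support.
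\item Ideals $\fkn_x$ prime to $S_0$ with $\N(\fkn_x)\to\infty$, and the principal congruence subgroups $U(\fkn_x)=\prod_vU_v(\ord_v\fkn_x)$.
\end{itemize}

In \cite{ST14} the groups $U_v(k)$ come from a Chevalley model or a Moy--Prasad filtration. We only use that $U_v(k)=K_v(k)$ for all $k$ at almost all $v$, and that at each remaining place $K_v(k+b)\subset U_v(k)$ and $U_v(k+b)\subset K_v(k)$ for some $b$ independent of $k$. Thus for any fixed, sufficiently divisible ideal $\fkc$,
\begin{equation}\label{e:levels}
K(\fkc\fkn_x)\subset U(\fkn_x),\qquad[U(\fkn_x):K(\fkc\fkn_x)]\ll1.
\end{equation}

Let $K_\infty^0$ be a maximal compact connected subgroup of $G_\infty$. A representation $\pi$ is $\xi$-cohomological if $H^*(\Lie G_\infty,K_\infty^0;\pi_\infty\otimes\xi)\ne0$. The multi-set $\cF_x$ consists of the discrete $\xi$-cohomological $\pi$, each counted with the weight
\[
a_x(\pi):=m_{\mathrm{disc}}(\pi)\,\widehat f_{S_0}(\pi_{S_0})\,\dim(\pi^{S_0,\infty})^{U^{S_0}(\fkn_x)}.
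\]
Here a superscript $S_0$ omits the factors in $S_0$. The cardinality of a part of $\cF_x$ means its total weight.

We quote two facts. First, since $\xi$ is regular, a unitary $\xi$-cohomological $\pi_\infty$ is a discrete series representation \cite{VZ84}, and hence $m_{\mathrm{disc}}(\pi)=m_{\mathrm{cusp}}(\pi)$ by \cite[Thm 4.3]{Wal84}. Second, the size of the family is given by the limit multiplicity formula (\cite[\S4]{Shi12}, \cite[Cor 9.22, 9.25]{ST16}; see \cite{Tak25} for the density principle used there). It says that there is $\kappa>0$ such that, for every well-behaved function $\widehat f_{S_0}$,
\begin{equation}\label{e:limit}
\lim_{x\to\infty}\vol\bigl(U^{S_0}(\fkn_x)\bigr)\,|\cF_x|=\kappa\,\pl(\widehat f_{S_0}).
\end{equation}
For Theorem \ref{t:growth} we only need the consequence, via \eqref{e:levels}, that
\begin{equation}\label{e:size}
|\cF_x|\asymp[K:K(\fkc\fkn_x)]\qquad\text{for large }x.
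\end{equation}

Define the smooth $G(\A_F^\infty)$-module $\cV:=\bigoplus_\pi(\pi^\infty)^{\oplus m_{\mathrm{cusp}}(\pi)}$, where $\pi$ runs over the cuspidal $\xi$-cohomological representations.

\begin{lem}\label{l:mult}
We have $\dim\Hom_K(\tau,\cV)\ll\dim\tau$, uniformly in the irreducible smooth representation $\tau$ of $K$.
\end{lem}

\begin{proof}
Let $U\subset\ker\tau$ be a sufficiently small open normal subgroup of $K$. Put $S_U:=G(F)\backslash G(\A_F)/UK_\infty^0$, and let $\cL_\xi$ be the local system on it defined by $\xi$. Cuspidal cohomology injects Hecke-equivariantly into Betti cohomology (\cite[Cor 5.5]{Bor81}, \cite[\S13]{Sch10}). So $\cV^U$ is isomorphic to a $K/U$-submodule of $\bigoplus_{i\le\dim G_\infty}H^i(S_U,\cL_\xi)$.

The orbifold $S_K$ is a finite disjoint union of quotients of a contractible space by arithmetic groups $\Gamma_1,\dots,\Gamma_s$, and $S_U\to S_K$ is a covering with group $K/U$. Therefore
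\[
\Hom_K\bigl(\tau,H^i(S_U,\cL_\xi)\bigr)\simeq\bigoplus_{j=1}^sH^i(\Gamma_j,\xi\otimes\tau^\vee).
\]
Arithmetic groups are of type $FP_\infty$ (\cite[\S11]{BS73}, \cite[VIII.5, VIII.9]{Bro82}). That is, $\Z$ has a resolution by free $\Z[\Gamma_j]$-modules of finite ranks $b_{ij}$, $i\ge0$. So the right side has dimension at most $\sum_jb_{ij}\dim\xi\dim\tau$, and the $b_{ij}$ do not depend on $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{t:growth}}

Fix $\fkc$ as in \eqref{e:levels}, and so divisible that every representation in the support of $\widehat f_{S_0}$ has a nonzero vector fixed by the $S_0$-part of $K(\fkc)$. Put $\fkn:=\fkc\fkn_x$. Since $\widehat f_{S_0}$ is bounded,
\[
a_x(\pi)\ll m_{\mathrm{cusp}}(\pi)\dim(\pi^\infty)^{K(\fkn)}.
\]
Let $\pi\in\cF_x^{\le A}$. The group $K/K(\fkn)=\prod_{v\mid\fkn}K_v(0)/K_v(\ord_v\fkn)$ acts on $(\pi^\infty)^{K(\fkn)}$, and every irreducible constituent has the form $\tau=\bigotimes_{v\mid\fkn}\tau_v$ with $\tau_v\in\Sigma_v(\ord_v\fkn)$. Summing over such $\tau$ and using Lemma \ref{l:mult}, we get
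\begin{equation}\label{e:main}
|\cF_x^{\le A}|\ll\sum_\tau\dim\tau\cdot\dim\Hom_K(\tau,\cV)\ll\sum_\tau(\dim\tau)^2=[K:K(\fkn)]\prod_{v\mid\fkn}\mu_v(\ord_v\fkn).
\end{equation}
By Proposition \ref{p:sparse} we have $\mu_v(k)\le q_v^{-k/7}$, except for the finitely many pairs $(v,k)$ with $k\ge1$ and $q_v^k<C^{42}$. So the product in \eqref{e:main} is $\ll\N(\fkn_x)^{-1/7}$. With \eqref{e:size} this is the first inequality of the theorem. Moreover \eqref{e:size} gives $|\cF_x|\ll\N(\fkn_x)^{m^2}$, so the second inequality holds with $\delta=1/(7m^2)$. \qed

\subsection{Concluding remarks}

Both main theorems are now proved. Shin and Templier also state a variant in which the degree is bounded at one place only \cite[Thm 6.1]{ST14}. For completeness we show that it too can be had without endoscopy or Galois representations. In case (i) the argument is Serre's, with integrality read off from Betti cohomology.

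\begin{prop}\label{p:one-place}
Fix a finite place $v\notin S_0$ and suppose that either
\begin{enumerate}[(i)]
\item $U_v:=U_v(0)$ is hyperspecial, $v\nmid\fkn_x$ for large $x$, and $G$ has positive $F_v$-rank, or
\item $\ord_v\fkn_x\to\infty$.
\end{enumerate}
Then $|\{\pi\in\cF_x:[\Q(\pi_v):\Q]\le A\}|/|\cF_x|\to0$.
\end{prop}

\begin{rem}
The rank condition in (i) only excludes tori which are anisotropic at $v$. For these every unramified $\pi_v$ is trivial, so the conclusion fails.
\end{rem}

\begin{proof}
In case (ii), repeat \eqref{e:main} with the constraint on $\tau_v$ imposed only at the given place. The ratio is then $\ll\mu_v(\ord_v\fkc\fkn_x)$, which tends to $0$.

In case (i), choose $t\in G(F_v)\setminus U_v$. Let $T$ be the Hecke operator of $U_vtU_v$, and let $T(\pi_v)\in\Q(\pi_v)$ be its eigenvalue on an unramified $\pi_v$. Choose a representation $\Xi$ of $\Res_{F/\Q}G$ over $\Q$ whose complexification contains $\xi$. Choose a $U(\cO_F)$-stable lattice $\Lambda\subset\Xi\otimes\A_\Q^\infty$ and an integer $D\ge1$ with $Dt^{\pm1}\Lambda\subset\Lambda$.

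For small $U\subset U(\cO_F)$ with factor $U_v$ at $v$, let $H_!$ be the image of $H_c^*(S_U,\cL_\Xi)$ in $H^*(S_U,\cL_\Xi)$. This is a $\Q$-vector space, and $DT$ preserves the lattice of classes which are integral with respect to $\Lambda$. The Hecke module $H_!\otimes\C$ contains the cuspidal cohomology, and is contained in the image of the cohomology of the discrete spectrum \cite[\S13]{Sch10}. By unitarity, all eigenvalues of $T$ on it have absolute value at most $|U_vtU_v/U_v|$. So for $\pi\in\cF_x$ with $x$ large, $D\,T(\pi_v)$ is an algebraic integer whose conjugates are bounded independently of $x$. If $[\Q(\pi_v):\Q]\le A$, then $T(\pi_v)$ lies in a fixed finite set $Z$.

The Satake transform of $T$ is a nonconstant trigonometric polynomial, and the unramified Plancherel measure has a density with respect to Lebesgue measure \cite[Prop 3.3]{ST16}. Hence the unramified unitary $\pi_v$ with $T(\pi_v)\in Z$ form a closed null subset of the unramified unitary dual, and its characteristic function $\widehat f_v$ is well-behaved. We conclude by applying \eqref{e:limit} with $S_0\cup\{v\}$ and $\widehat f_{S_0}\otimes\widehat f_v$ in place of $S_0$ and $\widehat f_{S_0}$.
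\end{proof}

The proof of Theorem \ref{t:growth} depends on the level subgroups being principal, as they are in \cite{ST14}. It gives no comparable saving for Serre's original family of level $\Gamma_0(N)$. At a prime level $\Gamma_0(p)$, for instance, only the trivial and Steinberg representations of $SL_2(\F_p)$ contribute, and both have rational characters.

\begin{thebibliography}{99}

\bibitem{Bin1} J.~Binder, \emph{Fields of rationality of cusp forms}, arXiv:1502.00976.

\bibitem{Bin2} J.~Binder, \emph{Fields of rationality of automorphic representations: the case of unitary groups}, arXiv:1605.09659.

\bibitem{Bor81} A.~Borel, \emph{Stable real cohomology of arithmetic groups II}, in: Manifolds and Lie groups, Progr. Math. 14, Birkh\"auser, 1981, 21--55.

\bibitem{BJ79} A.~Borel and H.~Jacquet, \emph{Automorphic forms and automorphic representations}, Proc. Sympos. Pure Math. 33, part 1, 1979, 189--207.

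\bibitem{BS73} A.~Borel and J.-P.~Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973), 436--491.

\bibitem{Bro82} K.~S.~Brown, \emph{Cohomology of groups}, Grad. Texts in Math. 87, Springer, 1982.

\bibitem{Car85} R.~W.~Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.

\bibitem{DL76} P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976), 103--161.

\bibitem{HC68} Harish-Chandra, \emph{Automorphic forms on semisimple Lie groups}, Lecture Notes in Math. 62, Springer, 1968.

\bibitem{How77} R.~Howe, \emph{Some qualitative results on the representation theory of $Gl_n$ over a $p$-adic field}, Pacific J. Math. 73 (1977), 479--538.

\bibitem{MP94} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994), 393--408.

\bibitem{MP96} A.~Moy and G.~Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996), 98--121.

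\bibitem{SS} K.~Sakugawa and S.~Sugiyama, \emph{Integrality of Hecke eigenvalues and the growth of Hecke fields}, arXiv:2401.11716.

\bibitem{SX91} P.~Sarnak and X.~Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991), 207--227.

\bibitem{Sch10} J.~Schwermer, \emph{Geometric cycles, arithmetic groups and their cohomology}, Bull. Amer. Math. Soc. 47 (2010), 187--279.

\bibitem{Ser97} J.-P.~Serre, \emph{R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}, J. Amer. Math. Soc. 10 (1997), 75--102.

\bibitem{Shi12} S.~W.~Shin, \emph{Automorphic Plancherel density theorem}, Israel J. Math. 192 (2012), 83--120.

\bibitem{ST14} S.~W.~Shin and N.~Templier, \emph{On fields of rationality for automorphic representations}, Compos. Math. 150 (2014), 2003--2053; arXiv:1302.6144.

\bibitem{ST16} S.~W.~Shin and N.~Templier, \emph{Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions}, Invent. Math. 203 (2016), 1--177.

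\bibitem{Tak25} Y.~Takanashi, \emph{A note on the Sauvageot density principle}, arXiv:2503.17958.

\bibitem{VZ84} D.~Vogan and G.~Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compos. Math. 53 (1984), 51--90.

\bibitem{Wal84} N.~Wallach, \emph{On the constant term of a square integrable automorphic form}, in: Operator algebras and group representations II, Pitman, 1984, 227--237.

\end{thebibliography}

\end{document}
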